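\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diver}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}
\theoremstyle{definition}
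\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Inner dilatation and branching in three-space]{Quasiregular maps in three-space with inner dilatation at most $\sqrt{2}$ do not branch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30C65; Secondary 35R45, 57M12}
\keywords{Martio conjecture, branch set, inner dilatation, free Lagrangians, quasiregular values}

\begin{abstract}
The Martio conjecture predicts that a non-constant quasiregular map in dimension $n \geq 3$ is a local homeomorphism if its inner dilatation is less than $2$. In dimension three, this conclusion has been known for general maps only when the dilatation is very close to $1$. We prove it for all maps with inner dilatation at most $\sqrt{2}$. We also show that any three-dimensional counterexample to the conjecture has a branch point of local index at most $4$. The proof combines three free Lagrangians for the multi-valued inverse with a lower bound for its stretching on spheres. By rescaling, we obtain an explicit small $K$ -theorem for quasiregular values.
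\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega \subset \R^n$ be a domain, $n \geq 2$. A continuous map $f \in W^{1,n}_\loc(\Omega, \R^n)$ is called \emph{$K$-quasiregular} if $\abs{Df}^n \leq K J_f$ almost everywhere (a.e.) in $\Omega$. We use the operator norm for matrices, and write $J_f = \det Df$. The least such $K \geq 1$ is the \emph{outer dilatation} $K_O(f)$. The \emph{inner dilatation} $K_I(f)$ is the least $K \geq 1$ for which
\begin{equation}\label{eq:inner}
	\abs{\cof Df(x)}^n \leq K J_f(x)^{n-1}
\end{equation}
for a.e.\ $x \in \Omega$, where $\cof A$ is the cofactor matrix of $A$. The \emph{branch set} $B_f$ consists of the points at which $f$ is not a local homeomorphism.

In the plane, holomorphic functions show that branching requires no distortion. For $n \geq 3$, on the other hand, every non-constant $1$-quasiregular map is the restriction of a M\"obius transformation. Martio, Rickman and V\"ais\"al\"a \cite[Theorem 4.6]{MRV3} deduced from this by compactness that a non-constant $f$ has an empty branch set once $K_I(f)$ is close enough to $1$; see also Gol'dshtein \cite{Goldshtein}. The simplest branched map is the winding map, given in cylindrical coordinates by $(r, \theta, z) \mapsto (r, 2\theta, z)$, and its inner dilatation is $2$. The \emph{Martio conjecture}, which goes back to \cite{Martio, MRV3}, states that this example is extremal: if $n \geq 3$ and $f$ is non-constant with $K_I(f) < 2$, then $B_f = \emptyset$.

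The conjecture is known under several additional assumptions. It holds if $B_f$ contains a rectifiable arc by Martio \cite{Martio}, if $f$ has bounded length distortion by Kauranen, Luisto and Tengvall \cite{KLT}, and if $1/J_f$ is sufficiently integrable by Tengvall \cite{Tengvall}. For general maps, the only explicit threshold in the literature that we are aware of is due to Rajala \cite{Rajala}. It exceeds $1$ only slightly; see the discussion in \cite{Tengvall}.

Our main result gives a threshold in dimension three which is the square root of the conjectured one.

\begin{thm}\label{thm:main}
	Let $\Omega \subset \R^3$ be a domain, and let $f \colon \Omega \to \R^3$ be a non-constant quasiregular map. If $K_I(f) \leq \sqrt{2}$, then $f$ is a local homeomorphism.
\end{thm}

If $\Omega = \R^3$, such a map is therefore a homeomorphism by Zorich's theorem. Theorem \ref{thm:main} does not settle the Martio conjecture: we leave the range $\sqrt{2} < K_I(f) < 2$ open, and we do not treat dimensions $n \geq 4$.

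\subsection{The minimal local index}

We obtain Theorem \ref{thm:main} from a bound that improves with the smallest value $d$ of the local index $i(x, f)$ on the branch set. In dimension three, Martio's work yields $K_I(f) > d/9$; see \cite[Corollary III.5.8]{Rickman}. This rules out counterexamples to the conjecture with $d \geq 18$. The following theorem rules out those with $d \geq 5$.

\begin{thm}\label{thm:index}
	Let $\Omega \subset \R^3$ be a domain, let $f \colon \Omega \to \R^3$ be a non-constant quasiregular map with $B_f \neq \emptyset$, and let $d = \min \{ i(x, f) : x \in B_f\}$. Then $K_I(f) > \kappa_d$, where
	\[
		\kappa_2 = \sqrt{2}, \qquad \kappa_3 = 1.7, \qquad \kappa_4 = 1.9, \qquad \kappa_d = 2 \quad \text{for } d \geq 5.
	\]
\end{thm}

The proof takes place near a point of index $d$, where we study the $d$ local inverses of $f$ in logarithmic polar coordinates. It has three ingredients.

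The first is a set of integral identities for the Jacobians, the radial derivatives, and the spherical Jacobians of the inverses. These are multi-valued versions of the \emph{free Lagrangians} that Iwaniec and Onninen \cite{IO} used for homeomorphisms between annuli. The first two identities also underlie Martio's estimates in \cite{Martio}. We combine all three into one integrand whose mean tends to zero.

The second ingredient is topological. Since $d$ is minimal, every small sphere around the branch value contains a point where all the inverses agree. On the same sphere, one of the inverses must also reach the opposite direction. This bounds from below the $L^3$-energy of the largest of the $d$ derivatives. The bound requires no information on the geometry of the branch set.

The third is an inequality for $3 \times 3$ matrices, which reduces the integrand to two cubic polynomials in one variable. If $K_I(f) \leq \kappa_d$, then it shows that the stretching forced by topology gives the integrand a positive mean on almost every sphere, which is a contradiction.

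\subsection{Quasiregular values}

Following Kangasniemi and Onninen, we say that $f \in W^{1,n}_\loc(\Omega, \R^n)$ has a \emph{$(K, \Sigma)$-quasiregular value} at $y_0 \in \R^n$ if
\[
	\abs{Df}^n \leq K J_f + \abs{f - y_0}^n \Sigma \qquad \text{a.e.\ in } \Omega,
\]
where $K \geq 1$ and $\Sigma \geq 0$. In \cite{KO-rescaling}, they proved a rescaling principle for such maps when $\Sigma \in L^{1+\eps}_\loc(\Omega)$. They deduced that a non-constant $f$ has local index $1$ on $f^{-1}\{y_0\}$ if $K$ is less than Rajala's constant. Their rescaling principle and Theorem \ref{thm:main} yield the following improvement in dimension three.

\begin{thm}\label{thm:values}
	Let $\Omega \subset \R^3$ be a domain, let $x_0 \in \Omega$, and let $f \in W^{1,3}_\loc(\Omega, \R^3)$ be continuous and non-constant, with a $(K, \Sigma)$-quasiregular value at $f(x_0)$ for some $K \geq 1$ and $\Sigma \in L^{1+\eps}_\loc(\Omega)$, $\eps > 0$. If
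	\begin{equation}\label{eq:inner_value}
		\abs{\cof Df}^{3/2} \leq 2^{1/4} J_f + \abs{f - f(x_0)}^3 \Sigma \qquad \text{a.e.\ in } \Omega,
	\end{equation}
	then $i(x_0, f) = 1$. In particular, $i(x_0, f) = 1$ whenever $K \leq 2^{1/4}$.
\end{thm}

We note that the optimal threshold for the outer constant $K$ is at most $2$ in every dimension, and is thus smaller than the value $2^{n-1}$ mentioned in \cite{KO-rescaling}. Indeed, the branched map $(r, \theta, z) \mapsto (r, 2\theta, 2z)$ has outer dilatation $2$; compare \cite{KLT}.

\section{Preliminaries on quasiregular maps}

We write $\B^3(x, r)$ for an open ball, $\B^3$ for the unit ball, and $t_+ = \max(t, 0)$. The surface measure of the unit sphere $\S^2$, normalized to have total mass $1$, is denoted by $\sigma$. For an invertible matrix $A$, we write $A^{-T}$ for the transpose of $A^{-1}$, so that $\cof A = (\det A) A^{-T}$.

\subsection{Local index and change of variables}

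The following facts are classical; see \cite[Chapter I and Theorem II.7.4]{Rickman}.

\begin{lemma}\label{lem:basic}
	Let $\Omega \subset \R^3$ be a domain, and let $f \colon \Omega \to \R^3$ be a non-constant quasiregular map.
	\begin{enumerate}[label=(\roman*)]
		\item The map $f$ is discrete and open. We have $i(x, f) \geq 1$ for all $x \in \Omega$, and $i(x, f) \geq 2$ if and only if $x \in B_f$.
		\item The map $f$ is differentiable with $J_f > 0$ a.e., it maps null sets to null sets, and $B_f$ is a null set.
		\item If $E \subset \Omega$ and $h \colon E \to \R$ are measurable, and $h J_f$ is non-negative or integrable, then
		\begin{equation}\label{eq:area}
			\int_E h J_f \dd x = \int_{\R^3} \sum_{x \in E \cap f^{-1}\{y\}} h(x) \dd y.
		\end{equation}
	\end{enumerate}
\end{lemma}

In particular, for such a map we may rewrite \eqref{eq:inner} as
\begin{equation}\label{eq:inner_inverse}
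	\abs{Df(x)^{-1}}^3 \leq K_I(f) \det \bigl( Df(x)^{-1} \bigr) \qquad \text{for a.e.\ } x \in \Omega.
\end{equation}

\subsection{Normal neighborhoods}

Let $U_f(x_0, \rho)$ denote the $x_0$-component of $f^{-1} \B^3(f(x_0), \rho)$. For the first two parts of the next lemma, see \cite[Lemma I.4.9 and Proposition I.4.10]{Rickman}. The third part is the bound on the inverse linear distortion; see \cite[Section II.4]{Rickman}.

\begin{lemma}\label{lem:normal}
	Let $f$ be as in Lemma \ref{lem:basic}, let $x_0 \in \Omega$, and write $U_\rho = U_f(x_0, \rho)$. Then there exists $\rho_0 > 0$ with the following properties.
	\begin{enumerate}[label=(\roman*)]
		\item For $\rho \leq \rho_0$, the set $U_\rho$ is compactly contained in $\Omega$, and the map $f \colon U_\rho \to \B^3(f(x_0), \rho)$ is proper. Moreover, $\diam U_\rho \to 0$ as $\rho \to 0$.
		\item For $\rho \leq \rho_0$ and $y \in \B^3(f(x_0), \rho)$, we have
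		\begin{equation}\label{eq:index_sum}
			\sum_{x \in U_\rho \cap f^{-1}\{y\}} i(x, f) = i(x_0, f).
		\end{equation}
		\item We have
		\[
			\limsup_{\rho \to 0} \frac{\max \{\abs{x - x_0} : x \in \partial U_\rho\}}{\min \{\abs{x - x_0} : x \in \partial U_\rho\}} < \infty.
		\]
	\end{enumerate}
\end{lemma}

For $\rho < \rho_0$, it follows that
\begin{equation}\label{eq:preimages}
	U_\rho = U_{\rho_0} \cap f^{-1} \B^3(f(x_0), \rho), \qquad
	\partial U_\rho = U_{\rho_0} \cap f^{-1} \partial \B^3(f(x_0), \rho).
\end{equation}
Indeed, the first identity is obtained by comparing \eqref{eq:index_sum} for $\rho$ and $\rho_0$, and the second one then holds since $f$ is open and is proper on $U_{\rho_0}$.

\section{Branch points of minimal index}

We now fix the setting in which Theorem \ref{thm:index} is proved. The device of working at a point of minimal index appears, for instance, in \cite{Tengvall}.

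\begin{defn}\label{def:setting}
	Let $f \colon \Omega \to \R^3$ be a non-constant quasiregular map with $B_f \neq \emptyset$ and $K_I(f) \leq K$. Let $d \geq 2$ be the minimum of $i(\cdot, f)$ on $B_f$. After translations, we assume that $i(0, f) = d$ and $f(0) = 0$. Let $\rho_0$ and $U_\rho$ be as in Lemma \ref{lem:normal} with $x_0 = 0$. We set
	\[
		U = U_{\rho_0}, \qquad D = \B^3(0, \rho_0) \setminus \{0\}, \qquad F(y) = U \cap f^{-1}\{y\},
	\]
	and $\tau(r) = \min \{ \abs{x} : x \in \partial U_r\}$.

	By Lemma \ref{lem:normal}, after multiplying $f$ and $\rho_0$ by a large constant, we may also assume that $\rho_0 > 1$, that $\overline{U_1}$ lies in an open ball contained in $U$, and that for some constant $H$ we have
	\begin{equation}\label{eq:round}
		\tau(r) \leq \abs{x} \leq H \tau(r) \qquad \text{for all } r \in (0, 1] \text{ and } x \in \partial U_r.
	\end{equation}
\end{defn}

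By \eqref{eq:index_sum}, we have $F(0) = \{0\}$. By \eqref{eq:index_sum} and Lemma \ref{lem:basic}, for a.e.\ $y \in D$ the fiber $F(y)$ consists of $d$ points of index $1$, at each of which $f$ is differentiable, $J_f > 0$, and \eqref{eq:inner_inverse} holds.

\subsection{Fibers consisting of one point}

The next lemma is the only place where the minimality of $d$ is needed. Its proof is a standard covering space argument.

\begin{lemma}\label{lem:single}
	In the setting of Definition \ref{def:setting}, for every $r \in (0, 1]$ there exists $y \in \partial \B^3(0, r)$ such that $F(y)$ is a single point.
\end{lemma}
\begin{proof}
	A branch point has index at least $d$. Hence, by \eqref{eq:index_sum}, a branch point in $U$ is the only point of its fiber. In view of \eqref{eq:preimages}, it suffices to show that $\partial U_r$ meets $B_f$.

	Suppose that it does not. Then $f \colon \partial U_r \to \partial \B^3(0, r)$ is a local homeomorphism of compact spaces with $d$ points in every fiber, and is thus a $d$-sheeted covering. Since the sphere is simply connected and $d \geq 2$, the set $\partial U_r$ contains two disjoint topological $2$-spheres $X_1$ and $X_2$. By the Jordan--Brouwer theorem, $X_k$ is the boundary of a bounded domain $G_k$. We have $\overline{G_k} \subset U$, as $X_k$ lies in a ball contained in $U$.

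	Since $f$ is open and $\abs{f} = r$ on $X_k$, we have $\abs{f} < r$ in $G_k$. The set $f G_k$ is thus open and relatively closed in $\B^3(0, r)$, and so it is the whole ball. Consequently, both $G_1$ and $G_2$ contain the origin. The connected set $G_1$ does not meet $\partial G_2$, because $\abs{f} < r$ on the former and $\abs{f} = r$ on the latter. Therefore $G_1 \subset G_2$, and by symmetry $G_1 = G_2$. This gives $X_1 = X_2$, a contradiction.
\end{proof}

\subsection{Push-forwards of functions}

Given $v \colon U \setminus \{0\} \to \R$, we define two functions on $D$ by
\[
	v_\sharp(y) = \sum_{x \in F(y)} i(x, f) v(x), \qquad v_{\max}(y) = \max_{x \in F(y)} v(x).
\]
These constructions go back to \cite{Martio} and \cite{MRV1}, respectively; see also \cite{Soultanis} for a Sobolev theory of the multi-valued inverse. We include a proof of the version that we use.

\begin{lemma}\label{lem:push}
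	In the setting of Definition \ref{def:setting}, let $v \colon U \setminus \{0\} \to \R$ be locally Lipschitz. Then $v_\sharp, v_{\max} \in C(D) \cap W^{1,3}_\loc(D)$, and for a.e.\ $y \in D$,
	\begin{align}
		\label{eq:grad_sum}
		\nabla v_\sharp(y) &= \sum_{x \in F(y)} Df(x)^{-T} \nabla v(x),\\
		\label{eq:grad_max}
		\abs{\nabla v_{\max}(y)} &\leq \max_{x \in F(y)} \abs{Df(x)^{-1}} \, \abs{\nabla v(x)}.
	\end{align}
	The right hand sides are in $L^3_\loc(D)$.
\end{lemma}
\begin{proof}
	Let $y \in D$. For small $\rho$, the sets $U_f(x, \rho)$ with $x \in F(y)$ are disjoint subsets of $U$ of small diameter. If $\abs{y' - y} < \rho$, then the indices of the points of $F(y') \cap U_f(x, \rho)$ add up to $i(x, f)$. The numbers $i(x, f)$ in turn add up to $d$, so $F(y')$ has no other points. The continuity of $v_\sharp$ and $v_{\max}$ at $y$ follows.

	The claim on the right hand sides holds since $f$ is proper on $U$, and since \eqref{eq:area} and \eqref{eq:inner_inverse} give
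	\[
		\int_D \sum_{x \in F(y)} \abs{Df(x)^{-1}}^3 \dd y = \int_U \abs{Df^{-1}}^3 J_f \dd x \leq K \abs{U}.
	\]

	Let then $X \in C^\infty_0(D, \R^3)$. The vector field $(\cof Df)^T (X \circ f)$ on $U$ is in $L^{3/2}$ and has compact support in $U \setminus \{0\}$. Its distributional divergence is $((\diver X) \circ f) J_f$. For smooth maps this formula is the Piola identity, and it extends to continuous $W^{1,3}$-maps by mollification. Using \eqref{eq:area} twice, we get
	\begin{align*}
		\int_D v_\sharp \diver X \dd y
		&= \int_U v \, ((\diver X) \circ f) J_f \dd x
		= - \int_U \ip{Df^{-T} \nabla v}{X \circ f} J_f \dd x\\
		&= - \int_D \sum_{x \in F(y)} \ip{Df(x)^{-T} \nabla v(x)}{X(y)} \dd y.
	\end{align*}
	This proves the claims on $v_\sharp$.

	Finally, let $w_k = k^{-1} \log \bigl( (e^{kv})_\sharp \bigr)$ for $k \geq 1$. Then we have
	\[
		v_{\max} \leq w_k \leq v_{\max} + k^{-1} \log d.
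	\]
	By \eqref{eq:grad_sum}, for a.e.\ $y$ the vector $\nabla w_k(y)$ is a convex combination of the vectors $Df(x)^{-T} \nabla v(x)$ with $x \in F(y)$. It is hence bounded by the right hand side of \eqref{eq:grad_max}. By weak compactness in $L^3_\loc(D)$, the uniform limit $v_{\max}$ is in $W^{1,3}_\loc(D)$ and obeys the same bound.
\end{proof}

\section{Free Lagrangians for the inverse}

We continue in the setting of Definition \ref{def:setting}. For a.e.\ $y \in D$, we write $F(y) = \{x_1, \dots, x_d\}$ and set
\begin{equation}\label{eq:M_def}
	\omega = \frac{y}{\abs{y}}, \qquad \xi_j = \frac{x_j}{\abs{x_j}}, \qquad M_j = \frac{\abs{y}}{\abs{x_j}} Df(x_j)^{-1}.
\end{equation}
The matrices $M_j$ are the derivatives of the local inverses of $f$, measured in the cylindrical metric $\abs{\mathrm{d}x}/\abs{x}$ on both sides. We only integrate expressions that are independent of the order of the points $x_j$. By \eqref{eq:inner_inverse},
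\begin{equation}\label{eq:cone}
	0 < \abs{M_j}^3 \leq K \det M_j.
\end{equation}

Let $\mu$ be the measure on $\R^3 \setminus \{0\}$ given by $\dd\mu(y) = (4\pi \abs{y}^3)^{-1} \dd y$. For $r \in (0, 1)$, let $A_r = \{y : r < \abs{y} < 1\}$, so that $\mu(A_r) = \log(1/r)$. In what follows, $O(1)$ denotes a quantity that stays bounded as $r \to 0$.

\begin{lemma}\label{lem:lagrangians}
	In the setting of Definition \ref{def:setting}, we have
	\begin{align}
		\label{eq:L1}
		\int_{A_r} \sum_{j=1}^d \det M_j \dd\mu &= \log \frac{1}{\tau(r)} + O(1),\\
		\label{eq:L2}
		\frac{1}{d} \int_{A_r} \sum_{j=1}^d \ip{M_j \omega}{\xi_j} \dd\mu &= \log \frac{1}{\tau(r)} + O(1),\\
		\label{eq:L3}
		\int_{A_r} \sum_{j=1}^d \ip{(\cof M_j) \omega}{\xi_j} \dd\mu &= \log \frac{1}{r}.
	\end{align}
\end{lemma}
\begin{proof}
	Let $V_r = U \cap f^{-1} A_r = U_1 \setminus \overline{U_r}$. By \eqref{eq:area}, every $h \in L^1(V_r)$ satisfies
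	\begin{equation}\label{eq:cyl_area}
		\int_{A_r} \sum_{j=1}^d h(x_j) \det M_j \dd\mu = \int_{V_r} h \dd\mu.
	\end{equation}
	The set $U_1$ is a fixed bounded neighborhood of $0$, and by \eqref{eq:round}, the set $\overline{U_r}$ lies between the closed balls of radii $\tau(r)$ and $H\tau(r)$ about $0$. Hence, the choice $h \equiv 1$ gives \eqref{eq:L1}.

	For \eqref{eq:L2}, we apply Lemma \ref{lem:push} to $v(x) = \log \abs{x}$. By \eqref{eq:grad_sum}, we have $\sum_j \ip{M_j \omega}{\xi_j} = \abs{y} \ip{\nabla v_\sharp(y)}{\omega}$. Integration along rays thus yields
	\[
		\int_{A_r} \sum_{j=1}^d \ip{M_j \omega}{\xi_j} \dd\mu = \int_{\S^2} \bigl( v_\sharp(\omega) - v_\sharp(r\omega) \bigr) \dd\sigma(\omega).
	\]
	By \eqref{eq:preimages} and \eqref{eq:round}, $v_\sharp(r\omega)$ differs from $d \log \tau(r)$ by at most $d \log H$, and \eqref{eq:L2} follows.

	For \eqref{eq:L3}, let $h(x) = \ip{\nabla \log \abs{f}(x)}{x}$. Then
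	\[
		\ip{(\cof M_j) \omega}{\xi_j} = \ip{\omega}{M_j^{-1} \xi_j} \det M_j = h(x_j) \det M_j.
	\]
	Define $w = \log \max(\abs{f}, r)$ in $U_1$, and $w = 0$ in $\R^3 \setminus U_1$. By \eqref{eq:preimages}, $w$ agrees in $U$ with a truncation of $\log \abs{f}$. It is hence a continuous function in $W^{1,3}(\R^3)$, and its gradient equals $\nabla \log \abs{f}$ a.e.\ in $V_r$ and vanishes a.e.\ elsewhere. Since $w = \log r$ near the origin, we obtain
	\[
		\int_{V_r} h \dd\mu = \int_{\S^2} \int_0^\infty \frac{\partial}{\partial t} w(t\xi) \dd t \dd\sigma(\xi) = \log \frac{1}{r}.
	\]
	Together with \eqref{eq:cyl_area}, this proves \eqref{eq:L3}.
\end{proof}

Both the unknown rate $\tau(r)$ and the term $\log(1/r)$ can now be eliminated. Given $\nu \geq 0$, we define for $M \in \R^{3 \times 3}$ and $\omega, \xi \in \S^2$ the quantity
\begin{equation}\label{eq:Q_def}
	Q_\nu(M, \omega, \xi) = \det M - \frac{1}{d} \ip{M\omega}{\xi} - \nu \ip{(\cof M)\omega}{\xi} + \frac{\nu}{d}.
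\end{equation}
Taking the corresponding linear combination of \eqref{eq:L1}--\eqref{eq:L3} gives the following.

\begin{cor}\label{cor:bounded}
	In the setting of Definition \ref{def:setting}, for every $\nu \geq 0$ we have
	\[
		\int_{A_r} \sum_{j=1}^d Q_\nu(M_j, \omega, \xi_j) \dd\mu = O(1).
	\]
\end{cor}

\section{Stretching on spheres}

In this section, we turn Lemma \ref{lem:single} into a lower bound for the function
\[
	\Lambda(y) = \max_{1 \leq j \leq d} \abs{M_j}.
\]
The analytic tool is a variant of Gehring's oscillation estimate on spheres \cite{Gehring}. The value of the constant is important for us, and we obtain it by the usual symmetrization argument.

\begin{lemma}\label{lem:oscillation}
	Let $\beta \in [0, 1)$, and let $u \in W^{1,3}(\S^2)$ be continuous with $\osc u = \max u - \min u \geq \pi$. Then
	\[
		\int_{\S^2} (\abs{\nabla u} - \beta)_+^3 \dd\sigma \geq 0.56 \, (1 - \beta)^3.
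	\]
\end{lemma}
\begin{proof}
	Let
	\[
		I = \int_0^\pi \frac{\dd t}{\sqrt{\sin t}} = \frac{\Gamma(1/4)^2}{\sqrt{2\pi}} = 5.244\ldots
	\]
	We show that every continuous $u \in W^{1,3}(\S^2)$ satisfies
	\begin{equation}\label{eq:osc}
		\frac{\osc u}{2} \leq \frac{\beta \pi}{2} + \Bigl( \frac{I}{2} \Bigr)^{2/3} \norm{(\abs{\nabla u} - \beta)_+}_{L^3(\sigma)}.
	\end{equation}
	This implies the claim with the constant $\pi^3/(2I^2) = 0.563\ldots$ in place of $0.56$.

	As $W^{1,3}(\S^2)$ embeds into $C(\S^2)$, both sides of \eqref{eq:osc} are continuous in the $W^{1,3}$-norm. We may therefore assume that $u$ is the restriction of a polynomial and is non-constant on $\S^2$. In particular, its level sets have measure zero. For $\min u < s < \max u$, define $\phi(s) \in (0, \pi)$ by
	\[
		\sigma(\{u < s\}) = \frac{1 - \cos \phi(s)}{2}.
	\]
	The distribution of $\phi \circ u$ under $\sigma$ is then $\frac{1}{2} \sin t \dd t$ on $(0, \pi)$, and hence
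	\begin{equation}\label{eq:weights}
		\int_{\S^2} \frac{\dd\sigma}{\sin \phi(u)} = \frac{\pi}{2}, \qquad
		\int_{\S^2} \frac{\dd\sigma}{\sin^{3/2} \phi(u)} = \frac{I}{2}.
	\end{equation}
	By the isoperimetric inequality on $\S^2$, for a.e.\ such $s$ the level set $\{u = s\}$ has length at least $2\pi \sin \phi(s)$. The coarea formula thus gives
	\[
		\int_{\S^2} \frac{\abs{\nabla u}}{\sin \phi(u)} \dd\sigma
		= \frac{1}{4\pi} \int_{\min u}^{\max u} \frac{\mathcal{H}^1(\{u = s\})}{\sin \phi(s)} \dd s \geq \frac{\osc u}{2}.
	\]
	We now obtain \eqref{eq:osc} by inserting $\abs{\nabla u} \leq \beta + (\abs{\nabla u} - \beta)_+$, and by using H\"older's inequality and \eqref{eq:weights}.
\end{proof}

\begin{prop}\label{prop:stretch}
	In the setting of Definition \ref{def:setting}, let $\beta \in [0, 1)$. Then for a.e.\ $r \in (0, 1)$,
	\[
		\int_{\S^2} (\Lambda(r\omega) - \beta)_+^3 \dd\sigma(\omega) \geq 0.56 \, (1 - \beta)^3.
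	\]
\end{prop}
\begin{proof}
	For $e \in \S^2$ and $x \neq 0$, let $v^e(x) \in [0, \pi]$ be the angle between $x$ and $e$. This function is locally Lipschitz, with $\abs{\nabla v^e(x)} \leq 1/\abs{x}$ a.e. By Lemma \ref{lem:push}, the function $u_e = (v^e)_{\max}$ is in $C(D) \cap W^{1,3}_\loc(D)$, and $\abs{y} \abs{\nabla u_e(y)} \leq \Lambda(y)$ for a.e.\ $y \in D$. Note also that $\Lambda \in L^3_\loc(D)$.

	Fix a countable dense set $E \subset \S^2$. By Fubini's theorem, for a.e.\ $r \in (0, 1)$ we have $\Lambda(r \, \cdot) \in L^3(\S^2)$, and for all $e \in E$,
	\begin{equation}\label{eq:slice}
		u_e(r \, \cdot) \in W^{1,3}(\S^2), \qquad \abs{\nabla_{\S^2} [u_e(r \, \cdot)]} \leq \Lambda(r \, \cdot) \quad \text{a.e.\ on } \S^2.
	\end{equation}
	Fix such an $r$. The difference $\abs{u_e - u_{e'}}$ is everywhere at most the angle between $e$ and $e'$. Thus, by uniform convergence and weak compactness, \eqref{eq:slice} holds for all $e \in \S^2$.

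	By Lemma \ref{lem:single}, there is a point $y \in \partial \B^3(0, r)$ with $F(y) = \{x\}$ for some $x$. We choose $e = x/\abs{x}$, so that $u_e(y) = 0$. On the other hand, $U_r$ is a bounded neighborhood of $0$, and hence the ray $\{-te : t > 0\}$ meets $\partial U_r$ at some point $z$. Then $\abs{f(z)} = r$ and $u_e(f(z)) = \pi$. Therefore $\osc u_e(r \, \cdot) = \pi$, and the claim follows from \eqref{eq:slice} and Lemma \ref{lem:oscillation}.
\end{proof}

\section{Bound on the inner dilatation}

It remains to compare Corollary \ref{cor:bounded} with Proposition \ref{prop:stretch}. We first bound $Q_\nu$ from below on the matrices that satisfy \eqref{eq:cone}, and then select the parameters $\nu$ and $\beta$.

\subsection{Step 1: A matrix inequality}

For $p \geq 0$ and $\gamma > 0$, consider the polynomial
\[
	P_{p, \gamma}(s) = (s - p)(s^2 - \gamma).
\]
Its minimum on $[0, \infty)$ is attained at $s = (p + \sqrt{p^2 + 3\gamma})/3$, and equals $-m_0(p, \gamma)$, where
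\begin{equation}\label{eq:m0}
	m_0(p, \gamma) = \frac{2}{27} \Bigl( (p^2 + 3\gamma)^{3/2} + p^3 - 9 p \gamma \Bigr).
\end{equation}
Moreover, if $3\beta > p$, then the quadratic polynomial
\[
	P_{p, \gamma}(s) - (s - \beta)^3 = (3\beta - p) s^2 - (3\beta^2 + \gamma) s + \beta^3 + p\gamma
\]
has minimum $-m_1(p, \gamma, \beta)$, where
\begin{equation}\label{eq:m1}
	m_1(p, \gamma, \beta) = \frac{(3\beta^2 + \gamma)^2}{4(3\beta - p)} - \beta^3 - p\gamma.
\end{equation}

\begin{lemma}\label{lem:matrix}
	Let $d \geq 2$, $K \geq 1$, $\nu \geq 0$, and $\beta > K\nu/3$. Suppose that $a \leq b$ are such that $m_0(p, \gamma) \leq a$ and $m_1(p, \gamma, \beta) \leq b$ for both of the pairs
	\begin{equation}\label{eq:pairs}
		(p, \gamma) = (\nu, K/d) \qquad \text{and} \qquad (p, \gamma) = (K\nu, 1/d).
	\end{equation}
	Then for all $\omega, \xi \in \S^2$ and all $M \in \R^{3 \times 3}$ with $0 < \abs{M}^3 \leq K \det M$, we have
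	\begin{align}
		\label{eq:small_sheet}
		K Q_\nu(M, \omega, \xi) &\geq -a,\\
		\label{eq:large_sheet}
		K Q_\nu(M, \omega, \xi) &\geq (\abs{M} - \beta)_+^3 - b.
	\end{align}
\end{lemma}
\begin{proof}
	Let $\Delta = \det M > 0$. We write $M = R \operatorname{diag}(\lambda_1, \lambda_2, \lambda_3) R'$, where $R, R' \in SO(3)$ and $\lambda_k > 0$. Then $\cof M = R \operatorname{diag}(\Delta/\lambda_1, \Delta/\lambda_2, \Delta/\lambda_3) R'$, and therefore
	\[
		\frac{1}{d} \ip{M\omega}{\xi} + \nu \ip{(\cof M)\omega}{\xi}
		\leq \Bigl\lvert \frac{M}{d} + \nu \cof M \Bigr\rvert
		= \max_k \Bigl( \frac{\lambda_k}{d} + \frac{\nu \Delta}{\lambda_k} \Bigr).
	\]
	Let $s = (K\Delta)^{1/3}$, so that $s \geq \abs{M}$. Every $\lambda_k$ is at most $s$, and consequently at least $\Delta/s^2 = s/K$. The convex function $t \mapsto t/d + \nu\Delta/t$ attains its maximum on $[s/K, s]$ at an endpoint. Substituting $t = s$ and $t = s/K$ along with $\Delta = s^3/K$, we arrive at
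	\[
		K Q_\nu(M, \omega, \xi) \geq \min \Bigl\{ (s - \nu) \Bigl( s^2 - \frac{K}{d} \Bigr), \ (s - K\nu) \Bigl( s^2 - \frac{1}{d} \Bigr) \Bigr\}.
	\]
	The two expressions are the values $P_{p, \gamma}(s)$ for the pairs \eqref{eq:pairs}. Thus, they are both at least $-a$, and also both at least $(s - \beta)^3 - b$. This proves \eqref{eq:small_sheet}, as well as \eqref{eq:large_sheet} in the case $\abs{M} \geq \beta$. If $\abs{M} < \beta$, then \eqref{eq:large_sheet} follows from \eqref{eq:small_sheet}, since $a \leq b$.
\end{proof}

\subsection{Step 2: Choice of the parameters}

We will apply \eqref{eq:large_sheet} to one of the matrices $M_j$, and \eqref{eq:small_sheet} to the remaining $d - 1$. The next lemma states that the total loss is smaller than the gain provided by Proposition \ref{prop:stretch}.

\begin{lemma}\label{lem:parameters}
	Let $d \geq 2$ and $K = \kappa_d$. Then there exist $\nu, \beta, a, b$ which satisfy the assumptions of Lemma \ref{lem:matrix}, with $\beta < 1$ and
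	\begin{equation}\label{eq:gap}
		b + (d - 1) a < 0.56 \, (1 - \beta)^3.
	\end{equation}
\end{lemma}
\begin{proof}
	For $d = 2$ and $K = \sqrt{2}$, we take $\nu = 7/12$ and $\beta = 1/2$. For the two pairs \eqref{eq:pairs}, formula \eqref{eq:m0} gives the values $0.025\ldots$ and $0.005\ldots$, while \eqref{eq:m1} gives the values $0.0415\ldots$ and $0.0411\ldots$. We may hence take $a = 0.026$ and $b = 0.042$, and \eqref{eq:gap} reads $0.068 < 0.07$.

	For $3 \leq d \leq 7$, we use the values in the following table. The entries $a$ and $b$ are again upper bounds obtained by substitution into \eqref{eq:m0} and \eqref{eq:m1}.
	\[
	\begin{array}{c|c|c|c|c|c|c|c}
		d & K & \nu & \beta & a & b & b + (d-1)a & 0.56 \, (1-\beta)^3\\ \hline
		3 & 1.7 & 0.40 & 0.35 & 0.042 & 0.067 & 0.151 & 0.15379\\
		4 & 1.9 & 0.32 & 0.30 & 0.041 & 0.061 & 0.184 & 0.19208\\
		5 & 2   & 0.30 & 0.30 & 0.031 & 0.041 & 0.165 & 0.19208\\
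		6 & 2   & 0.30 & 0.30 & 0.020 & 0.032 & 0.132 & 0.19208\\
		7 & 2   & 0.30 & 0.30 & 0.014 & 0.030 & 0.114 & 0.19208
	\end{array}
	\]

	For $d \geq 8$ and $K = 2$, we take $\nu = 0$ and $\beta = 0.1$. Both pairs then have $p = 0$ and $\gamma \leq 2/d \leq 1/4$. Thus, $m_1(0, \gamma, \beta) \leq 0.28^2/1.2 - 0.001 < 0.065$, and we may take $b = 0.065$ and $a = 2 (2/(3d))^{3/2} < 0.049$. Since $(d - 1) d^{-3/2}$ is decreasing for $d \geq 3$, we obtain
	\[
		b + (d - 1) a \leq 0.065 + 14 \cdot 12^{-3/2} < 0.402 < 0.40824 = 0.56 \cdot 0.9^3. \qedhere
	\]
\end{proof}

\subsection{Conclusion of the argument}

We can now prove Theorem \ref{thm:index}, which we restate for convenience.

\begin{customthm}{\ref{thm:index}}
	Let $\Omega \subset \R^3$ be a domain, let $f \colon \Omega \to \R^3$ be a non-constant quasiregular map with $B_f \neq \emptyset$, and let $d = \min \{ i(x, f) : x \in B_f\}$. Then $K_I(f) > \kappa_d$, where
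	\[
		\kappa_2 = \sqrt{2}, \qquad \kappa_3 = 1.7, \qquad \kappa_4 = 1.9, \qquad \kappa_d = 2 \quad \text{for } d \geq 5.
	\]
\end{customthm}
\begin{proof}
	Suppose instead that $K_I(f) \leq \kappa_d$. We may then assume that we are in the setting of Definition \ref{def:setting} with $K = \kappa_d$. Let $\nu, \beta, a, b$ be given by Lemma \ref{lem:parameters}, and let
	\[
		\delta = 0.56 \, (1 - \beta)^3 - b - (d - 1) a > 0.
	\]
	For a.e.\ $y \in D$, the matrices $M_j$ of \eqref{eq:M_def} satisfy \eqref{eq:cone}. We apply \eqref{eq:large_sheet} to one that has the largest norm, and \eqref{eq:small_sheet} to the others. This gives
	\[
		K \sum_{j=1}^d Q_\nu(M_j, \omega, \xi_j) \geq (\Lambda(y) - \beta)_+^3 - b - (d - 1) a.
	\]
	In polar coordinates $y = t\omega$, we have $\dd\mu = t^{-1} \dd t \dd\sigma$. Hence, Proposition \ref{prop:stretch} yields
	\[
		K \int_{A_r} \sum_{j=1}^d Q_\nu(M_j, \omega, \xi_j) \dd\mu \geq \delta \log \frac{1}{r}
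	\]
	for all $r \in (0, 1)$. As $r \to 0$, this contradicts Corollary \ref{cor:bounded}.
\end{proof}

Theorem \ref{thm:main} follows at once, since $\kappa_d \geq \sqrt{2}$ for every $d \geq 2$.

\section{The small $K$ -theorem for quasiregular values}

We end by proving Theorem \ref{thm:values}. The argument follows the proof of \cite[Theorem 1.3]{KO-rescaling}, with the additional observation that \eqref{eq:inner_value} passes to the rescaling limit. We use the following two results of Kangasniemi and Onninen.

\begin{thm}[{\cite[Theorem 1.2]{KO-Reshetnyak}, \cite[Theorem 1.1]{KO-rescaling}}]\label{thm:KO}
	Let $\Omega \subset \R^n$ be a domain, let $x_0 \in \Omega$, and let $f \in W^{1,n}_\loc(\Omega, \R^n)$ be continuous and non-constant, with a $(K, \Sigma)$-quasiregular value at $f(x_0)$ for some $K \geq 1$ and $\Sigma \in L^{1+\eps}_\loc(\Omega)$, $\eps > 0$.
	\begin{enumerate}[label=(\roman*)]
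		\item The set $f^{-1}\{f(x_0)\}$ is discrete.
		\item There are positive numbers $c_k$ and $r_k$ with $r_k \to 0$ such that the maps $h_k(x) = c_k (f(x_0 + r_k x) - f(x_0))$ converge, locally uniformly and weakly in $W^{1,n}(\B^n, \R^n)$, to a non-constant $K$-quasiregular map $h$.
	\end{enumerate}
\end{thm}

The fact that $r_k \to 0$ is part of the construction in \cite[Section 7]{KO-rescaling}. By part (i), the local index $i(x_0, f)$ is well defined as the degree $\deg(f, f(x_0), \B^n(x_0, r))$ for small $r$.

\begin{customthm}{\ref{thm:values}}
	Let $\Omega \subset \R^3$ be a domain, let $x_0 \in \Omega$, and let $f \in W^{1,3}_\loc(\Omega, \R^3)$ be continuous and non-constant, with a $(K, \Sigma)$-quasiregular value at $f(x_0)$ for some $K \geq 1$ and $\Sigma \in L^{1+\eps}_\loc(\Omega)$, $\eps > 0$. If \eqref{eq:inner_value} holds, then $i(x_0, f) = 1$. In particular, $i(x_0, f) = 1$ whenever $K \leq 2^{1/4}$.
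\end{customthm}
\begin{proof}
	Let $h_k$ and $h$ be as in Theorem \ref{thm:KO}. We first show that $K_I(h) \leq \sqrt{2}$. If $K \leq 2^{1/4}$, this follows from $\abs{\cof Dh}^3 \leq \abs{Dh}^6 \leq K^2 J_h^2$. Suppose then that \eqref{eq:inner_value} holds. By scaling,
	\[
		\abs{\cof Dh_k}^{3/2} \leq 2^{1/4} J_{h_k} + \abs{h_k}^3 \Sigma_k \qquad \text{a.e.\ in } \B^3,
	\]
	where $\Sigma_k(x) = r_k^3 \Sigma(x_0 + r_k x)$. The maps $h_k$ are locally uniformly bounded, and $\norm{\Sigma_k}_{L^1(\B^3)} = \norm{\Sigma}_{L^1(\B^3(x_0, r_k))} \to 0$. By the weak continuity of minors, see e.g.\ \cite{IM}, we have $\cof Dh_k \to \cof Dh$ weakly in $L^{3/2}(\B^3)$, and $J_{h_k} \to J_h$ in the sense of distributions. Hence, weak lower semicontinuity gives
	\[
		\int_{\B^3} \eta \abs{\cof Dh}^{3/2} \leq \liminf_{k \to \infty} \int_{\B^3} \eta \abs{\cof Dh_k}^{3/2} \leq 2^{1/4} \int_{\B^3} \eta J_h
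	\]
	for every non-negative $\eta \in C^\infty_0(\B^3)$. Thus $\abs{\cof Dh}^3 \leq \sqrt{2} J_h^2$ a.e., as claimed.

	By Theorem \ref{thm:main}, we now have $i(0, h) = 1$. Choose $s \in (0, 1)$ such that the origin is the only zero of $h$ in the closure of $\B^3(0, s)$. For large $k$, we have $\abs{h_k - h} < \abs{h}$ on $\partial \B^3(0, s)$, and the homotopy invariance of the degree yields
	\[
		\deg(f, f(x_0), \B^3(x_0, s r_k)) = \deg(h_k, 0, \B^3(0, s)) = \deg(h, 0, \B^3(0, s)) = 1.
	\]
	Since $r_k \to 0$, the left hand side equals $i(x_0, f)$ for large $k$.
\end{proof}

\end{document}
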